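\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title[The Boussinesq equation with arbitrary bounded data]{Direct and inverse problems for the Boussinesq equation with arbitrary bounded data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the initial value problem for the ill-posed Boussinesq equation for all real data that are bounded together with their derivatives, and we determine the maximal existence time exactly. No decay and no spectral assumption is needed. For Schwartz data, this removes all the hypotheses from the existence and blow-up theorems of Charlier and Lenells. We also express the two-sided existence time through the growth of the conserved densities.
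\end{abstract}

\maketitle

\noindent{\small{\sc AMS Subject Classification (2020)}: 35G25, 35Q15, 35R25, 37K15.}

\noindent{\small{\sc Keywords}: Boussinesq equation, inverse scattering, Weyl function, blow-up.}

\section{Introduction}

The equation
\begin{equation}\label{bouss}
u_{tt}=u_{xx}+(u^2)_{xx}+u_{xxxx}
\end{equation}
goes back to Boussinesq's work on long water waves \cite{B}. Its linearization amplifies the mode $e^{i\xi x}$, $|\xi|>1$, at the rate $|\xi|\sqrt{\xi^2-1}$. Smooth data therefore need not give rise to a solution, and the basic problem is to decide which data do, and for how long.

Zakharov \cite{Z} found a Lax pair for \eqref{bouss}. Deift, Tomei, and Trubowitz \cite{DTT} developed inverse scattering in the case when $u+\frac12$ decays; see also \cite{BDT}. The physical case of decaying $u$ was treated by Charlier and Lenells, first without solitons \cite{CL1} and then with solitons \cite{CL2}. In \cite[Theorems 2.8, 2.9, and 2.11]{CL2} they solve the initial value problem for Schwartz data and find the maximal existence time, under the following hypotheses. The function $u_t(\cdot,0)$ has mean zero. A spectral function $s_{11}$ has finitely many zeros, which are simple, avoid the jump contour and a further region, and obey a nondegeneracy or sign condition. Finally, sixteen limits of spectral functions at $k=\pm1$ are nonzero, a condition which fails even for zero data. This theory underlies the later work on soliton resolution \cite{CL3} and on blow-up profiles \cite{C}, and it is the most general existence theory for \eqref{bouss} on the line that we know of.

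Here we remove all of these hypotheses, as well as the decay of the data.
\begin{enumerate}[$-$]
\item Theorem \ref{mainth} constructs the unique solution up to a time $T$ read off from a Weyl function. It applies to all smooth data with bounded derivatives, such as periodic, quasiperiodic, or step-like data.
\item Theorem \ref{blowth} shows that no solution lives longer than $T$.
\item Theorem \ref{schwartzth} shows that all Schwartz data give Schwartz class solutions up to time $T$, and computes $T$ from the reflection coefficient in the mean zero case.
\item Theorem \ref{densityth} gives a formula of Cauchy--Hadamard type for the two-sided existence time. It involves only differential polynomials in the data.
\end{enumerate}
We do not characterize the set of all Weyl functions, and we do not study long-time asymptotics.

Several of the ideas have precedents. Hiding the bounded part of the spectrum inside a large disk is due to Zhou \cite{Zh} and, for higher order operators with decaying coefficients, to Deift and Zhou \cite{DZ}; our use of an entire unknown is closest to that of Bilman and Miller \cite{BM}. Kotani \cite{K}, building on \cite{SW}, constructed KdV flows for non-decaying data from Weyl functions, and Zhang \cite{Zg} obtained Weyl asymptotics for bounded Schr\"odinger and Dirac potentials by a fixed point argument. Vanishing lemmas for the Boussinesq equation appear in \cite{DTT,CL1,CL2}, and $\bar\partial$-methods in \cite{BZ}. Our vanishing lemma draws its positivity directly from the resolvent of the Lax operator, so the poles and singularities never have to be examined. Uniform bounds then come from compactness, and spatial decay from a Carleman estimate.

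The results are stated in Section \ref{mainsec}. Sections \ref{directsec} and \ref{inversesec} treat the direct and inverse problems. Sections \ref{schwartzsec} and \ref{densitysec} prove Theorems \ref{schwartzth} and \ref{densityth}. The appendix contains the Carleman estimate.

\subsection{Notation}
\begin{enumerate}[$-$]
\item $\mathcal B$ is the space of smooth real functions on $\R$ which are bounded together with all their derivatives, and $\mathcal S$ is the Schwartz space. Except in the appendix, $\|\cdot\|$ is the supremum norm in $x$.
\item $\omega=e^{2\pi i/3}$, $\Gamma=\omega\R\cup\omega^2\R$, and $\Omega=\{z: |z|>R,\ \dist(z,\Gamma)>1\}$.
\item $\Sigma=\{\zeta:\re\zeta>R_1,\ |\im\zeta|<3\}$. The number $R_1>R$ is increased whenever necessary.
\item The \emph{Cauchy vector} of a function $\psi(x)$ is $(\psi,\psi_x,\psi_{xx})^T$. A star denotes the conjugate transpose.
\item $\mathcal Cg(\mu)=\frac1\pi\int_\C\frac{g(\nu)}{\mu-\nu}\,dA(\nu)$, so that $\bar\partial\,\mathcal Cg=g$.
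\end{enumerate}

\section{Main results}\label{mainsec}

As in \cite{CL2}, we work with the system
\begin{equation}\label{system}
u_t=v_x,\qquad v_t=u_x+(u^2)_x+u_{xxx},
\end{equation}
with initial data $u_0,v_0\in\mathcal B$. A \emph{bounded solution} on $\R\times[0,T)$ is a smooth real solution which, together with all its derivatives, is bounded on $\R\times[0,\tau]$ for each $\tau<T$.

\subsection{The direct problem}
Let
\begin{equation}\label{Ldef}
L=\partial_x^3+a\partial_x+b,\qquad a=\frac{1+2u}{4},\qquad b=\frac{a_x}{2}+\frac{iv}{4\sqrt3}.
\end{equation}
Unless a time is indicated, we take $(u,v)=(u_0,v_0)$. The equation $L\psi=z^3\psi$ becomes, for $m=\psi_x/\psi$,
\begin{equation}\label{riccati}
m_{xx}+3mm_x+m^3+am+b=z^3.
\end{equation}
It has the formal solution $z+\sum_{j\ge1}m_j(x)z^{-j}$, where $3m_1=-a$, $3m_2=a_x-b$, and, for $j\geq1$,
\begin{equation}\label{recursion}
3m_{j+2}+3m_{j+1}'+m_j''+am_j+\tfrac32\!\sum_{p+q=j}\!(m_pm_q)'+3\!\!\sum_{p+q=j+1}\!\!m_pm_q+\!\!\sum_{p+q+r=j}\!\!m_pm_qm_r=0 .
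\end{equation}
The $m_j$ are the conserved densities of \eqref{system}.

\begin{proposition}[Weyl function]\label{weylprop}
There are an absolute constant $\epsilon\in(0,\frac14)$ and an $R$, depending only on a bound for $a,a_x,a_{xx},b$, such that for each $z\in\Omega$ equation \eqref{riccati} has exactly one solution $m(\cdot,z)$ with $\|m-z\|\le\epsilon$. The functions $m$ and $m_x$ are holomorphic in $z$. As $z\to\infty$ in $\Omega$, uniformly in $x\in\R$,
\[
m\sim z+\sum_{j\ge1}m_jz^{-j},\qquad m_x\sim\sum_{j\ge1}m_j'z^{-j}.
\]
\end{proposition}

The existence time measures how nearly $m$ continues analytically across the ray $\omega\R_+$.

\begin{definition}\label{Tdef}
A number $\tau\ge0$ is \emph{admissible} if there are $R_1$ and $C$ such that, for each $x\in\R$, some holomorphic function $h(x,\cdot)$ on $\Sigma$ satisfies
\[
|h(x,\zeta)-\omega\zeta|\le C\quad\text{on }\Sigma,\qquad |h(x,\zeta)-m(x,\omega\zeta)|\le Ce^{-3\tau|\zeta|^2}\quad\text{on }\Sigma\cap\{|\im\zeta|>1\}.
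\]
We let $T=T(u_0,v_0)\in[0,\infty]$ be the supremum of the admissible $\tau$.
\end{definition}

\subsection{The inverse problem}
Let $Y=(1,m,Y_3)^T$, where $Y_3=m_x+m^2$. The spectral data consist of the single function $Y(0,z)$ for large $z\in\Omega$.

\begin{problem}\label{prob}
Given $x\in\R$ and $t\geq0$, find an entire function $f(x,t,\cdot):\C\to\C^{1\times3}$ such that
\begin{enumerate}[$(a)$]
\item $|f(x,t,\mu)|\le Ce^{C|\mu|^{2/3}}$ for some $C$;
\item the function $n(x,t,z):=f(x,t,z^3)\,Y(0,z)\,e^{-xz+i\sqrt3\,tz^2}$ is $1+O(z^{-1})$ as $z\to\infty$ in every closed sector which meets $\Gamma$ only at $0$.
\end{enumerate}
\end{problem}

\begin{theorem}[Solution of the initial value problem]\label{mainth}
Let $u_0,v_0\in\mathcal B$. Problem \ref{prob} has a unique solution for each $(x,t)\in\R\times[0,T)$. The limit $n_1=\lim_{z\to\infty}z(n-1)$ exists in the above sectors, and
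\begin{equation}\label{recover}
u=-\tfrac12-6\,\partial_xn_1,\qquad v=-6\,\partial_tn_1
\end{equation}
is the unique bounded solution of \eqref{system} on $\R\times[0,T)$ with initial data $u_0,v_0$.
\end{theorem}

\subsection{Blow-up}

\begin{theorem}[Blow-up]\label{blowth}
If \eqref{system} has a bounded solution on $\R\times[0,T')$ with initial data $u_0,v_0\in\mathcal B$, then $T'\le T$.
\end{theorem}

Thus a local solution exists if and only if $T>0$, and a global one if and only if $T=\infty$.

\subsection{Schwartz class solutions}
A \emph{Schwartz class solution} of \eqref{bouss} on $\R\times[0,T)$ is a smooth real solution such that $u(\cdot,t)$ is bounded in $\mathcal S$ for $t\in[0,\tau]$, for each $\tau<T$.

For $u_0,v_0\in\mathcal S$, we recall the reflection coefficient $r_1$ of \cite{CL1,CL2} for small $k$ in the segment $(0,i)$. The numbers $l_j=\frac{i}{2\sqrt3}(\omega^jk+\omega^{-j}k^{-1})$ are the roots of
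\begin{equation}\label{kmu}
l^3+\frac l4=\mu,\qquad \mu=\frac{k^3+k^{-3}}{24\sqrt3\,i}>0,
\end{equation}
with $l_1=\bar l_2$ and $l_3>0$. For $j=1,2$, let $\psi_j$ be the solution of $L\psi=\mu\psi$ with $\psi_j\sim e^{l_jx}$ as $x\to+\infty$. As $x\to-\infty$, we have $\psi_j=s_{1j}e^{l_1x}+s_{2j}e^{l_2x}+o(|e^{l_1x}|)$. Then $r_1=s_{12}/s_{11}$. This is well-defined for small $k$ for all data, because $s_{11}\to1$ as $k\to0$.

\begin{theorem}[Arbitrary Schwartz data]\label{schwartzth}
Let $u_0,u_1\in\mathcal S$ be real-valued, let $v_0(x)=\int_{-\infty}^xu_1$, and let $T=T(u_0,v_0)$. Then \eqref{bouss} has a unique Schwartz class solution on $\R\times[0,T)$ with $u(\cdot,0)=u_0$ and $u_t(\cdot,0)=u_1$. It is given by \eqref{recover}, and there is no such solution on a longer time interval. If $\int_\R u_1=0$, then
\begin{equation}\label{Tr}
T=\liminf_{(0,i)\ni k\to0}\;4|k|^2\ln\frac1{|r_1(k)|}.
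\end{equation}
\end{theorem}

For the data covered by \cite{CL2}, \eqref{Tr} agrees with the time defined there, since both are the maximal existence time.

\subsection{Conserved densities and global solutions}
By time reversal, $T_-:=T(u_0,-v_0)$ is the backward existence time.

\begin{theorem}[Two-sided existence time]\label{densityth}
For all $u_0,v_0\in\mathcal B$,
\begin{equation}\label{CH}
\min(T,T_-)=\frac1{6e}\liminf_{j\to\infty}\;j\,\|m_j\|^{-2/j}.
\end{equation}
\end{theorem}

In particular, the solution exists for all $t\in\R$ if and only if $\|m_j\|^{1/j}=o(\sqrt j)$. If $v_0=0$, then \eqref{CH} is a formula for $T$ itself.

\section{The direct problem}\label{directsec}

\subsection{Lax pair}
Let $A=-i\sqrt3(\partial_x^2+\frac23a)$. For any smooth complex $a$ and $b=\frac12a_x+iq$, the operator $L_t-[A,L]$ has order at most one. It vanishes if and only if $a_t=2\sqrt3\,q_x$ and $q_t=\frac{\sqrt3}6(a_{xxx}+4aa_x)$. Under \eqref{Ldef}, this is the system \eqref{system}.

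\subsection{Proof of Proposition \ref{weylprop}}
For $w=m-z$, equation \eqref{riccati} reads $E(w)=0$, where
\begin{equation}\label{Edef}
E(w)=Dw+\tfrac32(w^2)_x+3zw^2+w^3+a(z+w)+b,\qquad D=\partial_x^2+3z\partial_x+3z^2 .
\end{equation}
We have $D=(\partial_x-\rho_1)(\partial_x-\rho_2)$ with $\rho_j=(\omega^j-1)z$. For $z\in\Omega$, both numbers $|\re\rho_j|$ exceed $\sqrt3$, and one of them is at least $c|z|$. On bounded continuous functions, $(\partial_x-\rho)^{-1}$ has norm $|\re\rho|^{-1}$, and $\partial_x(\partial_x-\rho)^{-1}=I+\rho(\partial_x-\rho)^{-1}$. Hence
\begin{equation}\label{Dinv}
\|\partial_x^dD^{-1}\|\le C|z|^{d-1},\qquad d=0,1,2 .
\end{equation}
The bounded solutions of $E(w)=0$ are the fixed points of
\[
\mathcal Fw=-D^{-1}\big(3zw^2+w^3+a(z+w)+b\big)-\tfrac32\partial_xD^{-1}(w^2).
\]
On the ball $\|w\|\le\epsilon$, this map has Lipschitz constant at most $C\epsilon+C\|a\|/|z|$. Moreover,
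\[
\mathcal F0=-\frac a{3z}+D^{-1}\Big(\frac{a_{xx}}{3z}+a_x-b\Big)=O(z^{-1}).
\]
So for small $\epsilon$ and large $R$, $\mathcal F$ is a $\frac12$-contraction of the ball. Its fixed point $w$ is smooth in $x$, and $w,w_x$ are holomorphic in $z$.

If $\tilde w$ lies in the ball and has bounded derivatives, then $\tilde w-\mathcal F\tilde w=D^{-1}E(\tilde w)$. Together with \eqref{Dinv}, this gives
\begin{equation}\label{stability}
\|w-\tilde w\|\le2\|D^{-1}E(\tilde w)\|,\qquad\|w_x-\tilde w_x\|\le C|z|\,\|w-\tilde w\|+C\|E(\tilde w)\|.
\end{equation}
For $\tilde w=\sum_{j\le N}m_jz^{-j}$ we have $E(\tilde w)=O(z^{1-N})$. Since $N$ is arbitrary, the expansions follow. \qed

\medskip
For fixed $z$, the functions $m,m_x,m_{xx}$ are bounded in terms of the bounds on the coefficients. By the Arzel\`a--Ascoli theorem and uniqueness, $Y(x,z)$ therefore depends continuously on $(a,b)$ under locally uniform convergence with these bounds fixed.

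\subsection{Symmetry and positivity}
The function $\psi(x,z)=\exp\int_0^xm(x',z)dx'$ solves $L\psi=z^3\psi$. Its Cauchy vector is $\psi Y$, and
\begin{equation}\label{Yasy}
Y=\big(1,\ z+O(z^{-1}),\ z^2+O(1)\big)^T,\qquad e^{-\epsilon|x|}\le|\psi(x,z)e^{-xz}|\le e^{\epsilon|x|}.
\end{equation}
Let
\[
J=\begin{pmatrix}a&0&1\\0&-1&0\\1&0&0\end{pmatrix},\qquad[\psi,\phi]=\psi_{xx}\bar\phi-\psi_x\bar\phi_x+\psi\bar\phi_{xx}+a\psi\bar\phi .
\]
Thus $[\cdot,\cdot]$ is the Hermitian form $J$ applied to Cauchy vectors, and $J$ has one positive and two negative eigenvalues. Since $b+\bar b=a_x$,
\begin{equation}\label{lagrange}
\partial_x[\psi,\phi]=(L\psi)\bar\phi+\psi\,\overline{L\phi}.
\end{equation}
The set $\Omega$ is invariant under $z\mapsto-\bar z$. Suppressing $x$, define the following holomorphic functions on $\Omega$:
\begin{align*}
\alpha(z)&=-\overline{Y_3(-\bar z)}-a=-z^2+O(1),&\beta(z)&=\overline{m(-\bar z)}=-z+O(z^{-1}),\\
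\Delta(z)&=Y(-\bar z)^*JY(z)=3z^2+O(1),&Y^\sharp(z)&=\Delta(z)^{-1}Y(-\bar z)^*J=O(1).
\end{align*}
We take $R$ so large that $\Delta\ne0$ on $\Omega$.

\begin{lemma}\label{orthlemma}
\begin{enumerate}[$(a)$]
\item If $z\ne z'$ lie in $\Omega$ and $z^3=z'^3$, then $Y^\sharp(z')Y(z)=0$. Equivalently,
\begin{equation}\label{plane}
Y_3(z)=\alpha(z')+\beta(z')m(z).
\end{equation}
\item If all three cube roots $z_0,z_1,z_2$ of $\mu$ lie in $\Omega$, then
\begin{equation}\label{resolution}
I=\sum_{j=0}^2Y(z_j)Y^\sharp(z_j).
\end{equation}
In this case, a solution of $L\psi=\mu\psi$ whose Cauchy vector is $O(e^{x\re z_0+|x|/2})$ on $\R$ is a multiple of $\psi(\cdot,z_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{lagrange}, $[\psi(\cdot,z),\psi(\cdot,-\bar z')]$ is constant. By \eqref{Yasy}, it is $O(e^{x\re(z-z')+2\epsilon|x|})$. Since $|\re(z-z')|>\sqrt3$, it vanishes. This proves $(a)$ and \eqref{resolution}. For the last claim, write the solution as $\sum c_j\psi(\cdot,z_j)$. Applying $Y^\sharp(x,z_j)$ to its Cauchy vector gives $c_j\psi(x,z_j)=O(e^{x\re z_0+|x|/2})$. By \eqref{Yasy}, $c_1=c_2=0$.
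\end{proof}

The next lemma contains all that we need to know about the bounded part of the spectrum.

\begin{lemma}\label{herglotz}
Fix $x\in\R$. There is a holomorphic matrix function $M(\mu)$ on $\{\re\mu>0\}$ such that $M+M^*\ge0$ and, for large $|\mu|$,
\begin{equation}\label{Mformula}
M(\mu)=2\Delta(z)^{-1}Y(z)Y(-\bar z)^*-J^{-1},\qquad z=\mu^{1/3},\quad|\arg z|<\pi/6 .
\end{equation}
\end{lemma}

\begin{proof}
The operator $L$ with domain $H^3(\R)$ is skew-adjoint on $L^2(\R)$. For $\re\mu>0$, let $S_\pm$ be the space of solutions of $L\phi=\mu\phi$ which are in $H^3$ near $\pm\infty$. Then $S_+\cap S_-=\{0\}$. Let $\eta$ be smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. For any solution $\phi$, put
\[
\phi_-=\eta\phi+(\mu-L)^{-1}\big(L(\eta\phi)-\mu\eta\phi\big),\qquad\phi_+=\phi-\phi_- .
\]
The resolvent acts here on a compactly supported function, and $\phi_\pm\in S_\pm$. Identify solutions with their Cauchy vectors at $x$. Then the projection $P(\mu):\phi\mapsto\phi_-$ is a holomorphic matrix function.

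By \eqref{lagrange}, the form $[\cdot,\cdot]$ at $x$ is positive definite on $S_-$ and negative definite on $S_+$. Hence
\[
\re[(2P-I)\phi,\phi]=[\phi_-,\phi_-]-[\phi_+,\phi_+]\ge0,
\]
so $M=(2P-I)J^{-1}$ satisfies $M+M^*\ge0$. The signature of $J$ also shows that $\dim S_-\le1$.

For large $\mu$, we have $\psi(\cdot,z)\in S_-$. Since $\psi(\cdot,-\bar z)$ decays at $+\infty$, \eqref{lagrange} shows that $Y^\sharp(z)$ annihilates $S_+$. Thus $P=Y(z)Y^\sharp(z)$, which gives \eqref{Mformula}.
\end{proof}

\subsection{Time evolution and proof of Theorem \ref{blowth}}
Let $(u,v)$ be a real solution with all derivatives bounded on $\R\times[0,\tau]$. Let $m(x,t,z)$ be the Weyl function at time $t$, with $R$ independent of $t$. For $x\in\R$ and $\zeta\in\Sigma$, consider the ordinary differential equation
\begin{equation}\label{tric}
w_t=Q(t,w):=-i\sqrt3\big(\alpha_x+\beta_xw+\beta(\alpha+\beta w-w^2)+\tfrac23a_x\big),
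\end{equation}
where $\alpha,\beta$ are evaluated at $(x,t,\zeta)$. Its coefficients are continuous in $t$ and holomorphic in $\zeta$ on all of $\Sigma$.

\begin{lemma}\label{timelemma}
\begin{enumerate}[$(a)$]
\item If $\zeta\in\Sigma$ and $|\im\zeta|>1$, then $w=m(x,t,\omega\zeta)$ solves \eqref{tric}.
\item Given $K\geq1$, there are $R_1$ and $C$ such that the following holds for all $x\in\R$ and $\zeta\in\Sigma$. A solution of \eqref{tric} which lies in the disk $|w-\omega\zeta|\le K$ at $t=\tau$ exists and stays in this disk on $[0,\tau]$. Any two such solutions satisfy
\[
|w(0)-\tilde w(0)|\le Ce^{-3\tau|\zeta|^2+C|\zeta|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ Let $z=\omega\zeta$. All cube roots of $z^3$ lie in $\Omega$. Since $L_t=[A,L]$, the function $\psi(\cdot,z)$ at $t=0$ extends to a joint solution of $L\psi=z^3\psi$ and $\psi_t=A\psi$. Its Cauchy vector obeys a linear equation in $t$ whose coefficients are bounded in $x$. It is therefore nonzero and $O(e^{x\re z+\epsilon|x|})$ for each $t$. By Lemma \ref{orthlemma}$(b)$, $\psi_x/\psi=m(x,t,z)$ for all $t$. Hence $m_t=-i\sqrt3\,\partial_x(Y_3+\frac23a)$. Substituting $Y_3=\alpha+\beta m$ from \eqref{plane}, and $m_x=Y_3-m^2$, we obtain \eqref{tric}.

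$(b)$ By \eqref{riccati} and \eqref{Yasy}, $\partial_xY_3=z^3-am-b-mY_3=O(z)$. So $\alpha_x=O(\zeta)$ and $\beta_x=O(\zeta^{-1})$. In the disk,
\[
\alpha+\beta w-w^2=-(w-\omega\zeta)(w-\omega^2\zeta)+O(1)=-i\sqrt3\,\zeta(w-\omega\zeta)+O(1).
\]
It follows that
\[
Q=3\zeta^2(w-\omega\zeta)+O(\zeta),\qquad\partial_wQ=3\zeta^2+O(\zeta).
\]
On $\Sigma$ we have $\re\zeta^2\ge|\zeta|^2-18$. So for large $R_1$, the first formula shows that $\partial_t|w-\omega\zeta|^2>0$ on the boundary of the disk, which is therefore invariant backward in time. The second formula gives the estimate for the difference.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blowth}]
Let $0<\tau<T'$. Let $h(x,\zeta)$ be the value at $t=0$ of the solution of \eqref{tric} with $w(\tau)=\omega\zeta$. By Lemma \ref{timelemma} with $K=1$, this function is holomorphic on $\Sigma$ and $|h-\omega\zeta|\le1$. For $|\im\zeta|>1$, it differs from $m(x,0,\omega\zeta)$ by at most $Ce^{-3\tau|\zeta|^2+C|\zeta|}$. So every number in $[0,\tau)$ is admissible.
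\end{proof}

\section{The inverse problem}\label{inversesec}

We will use Problem \ref{prob} with an arbitrary \emph{base point} $y\in\R$. This means that $n$ is replaced by
\[
n=f(z^3)Y(y,z)e^{-\theta(z)},\qquad\theta(z)=(x-y)z-i\sqrt3\,tz^2 .
\]
Let $\Phi(y,\mu)$ be the matrix taking the Cauchy vector at $0$ of a solution of $L\psi=\mu\psi$ to its Cauchy vector at $y$. It is entire in $\mu$, with $|\Phi^{\pm1}|\le Ce^{C|\mu|^{1/3}}$. Moreover,
\[
\Phi(y,z^3)Y(0,z)=\psi(y,z)Y(y,z),\qquad\psi(y,z)=e^{yz}(1+O(z^{-1})).
\]
Hence $f\mapsto f\,\Phi(y,\cdot)$ maps the solutions for the base point $y$ bijectively onto those for the base point $0$. The same is true for the \emph{homogeneous} problem, in which $n=O(z^{-1})$ is required.

\subsection{A vanishing lemma}
We need four classical facts from function theory; see \cite{L}.
\begin{enumerate}[(F1)]
\item An entire function of order less than $1$ which is bounded on a line is constant.
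\item If $f\not\equiv0$ is entire and $|f|\le Ce^{C|\mu|^{2/3}}$, then $H(\varphi)=\limsup_{r\to\infty}r^{-2/3}\ln|f(re^{i\varphi})|$ is finite and continuous.
\item A bounded holomorphic function on $\{|z|\ge r,\ \varphi_0-\frac\pi2\le\arg z\le\varphi_0\}$ which is $O(e^{-c|z|^2})$, $c>0$, on $\arg z=\varphi_0$ vanishes identically.
\item A holomorphic function with nonnegative real part on $\{\re\mu>0\}$ is $O(1/\re\mu)$ on bounded sets and has finite nontangential limits almost everywhere on $i\R$.
\end{enumerate}

\begin{lemma}[Vanishing lemma]\label{vanishing}
For any $u_0,v_0\in\mathcal B$, $x\in\R$, and $t\ge0$, the homogeneous version of Problem \ref{prob} has only the solution $f=0$.
\end{lemma}

\begin{proof}
Take $y=x$, so that $\theta(z)=-i\sqrt3\,tz^2$. Then $\overline{\theta(-\bar z)}=-\theta(z)$ and $\re\theta(z)=\sqrt3\,t|z|^2\sin(2\arg z)$. Whenever the cube roots $z_j$ of $\mu$ lie in $\Omega$, \eqref{resolution} gives
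\begin{align}
f(\mu)&=\sum_jn(z_j)e^{\theta(z_j)}Y^\sharp(z_j),\label{frep}\\
f(\mu)J^{-1}f(-\bar\mu)^*&=\sum_j\frac{n(z_j)\overline{n(-\bar z_j)}}{\Delta(z_j)}.\label{quad}
\end{align}
If $t=0$, then \eqref{frep} shows that $f\to0$ along $i\R$, so $f=0$ by (F1). From now on, let $t>0$.

\emph{Step 1: $n=0$ on the two components of $\Omega$ which meet $i\R$.} The left-hand side of \eqref{quad} is entire of order at most $\frac23$ and tends to $0$ along $i\R$. By (F1), it vanishes. Let
\[
F(\mu)=f(\mu)M(\mu)f(-\bar\mu)^*,\qquad\re\mu>0 .
\]
By \eqref{Mformula}, for large $|\mu|$ and $z=\mu^{1/3}$ with $|\arg z|<\pi/6$,
\[
F(\mu)=2\,n(z)\overline{n(-\bar z)}/\Delta(z)=O(|\mu|^{-4/3}).
\]
Cauchy's theorem therefore gives
\begin{equation}\label{intzero}
\int_\R F(\delta+is)\,ds=0\qquad\text{for all }\delta>0 .
\end{equation}

Fix a large $s_0$. For $|s|>s_0$, $F$ is continuous up to the point $is$. The cube roots of $is$ are $z$, $-\bar z$, and a purely imaginary number $z_0$. We have $\Delta(-\bar z)=\overline{\Delta(z)}$ and $\Delta(z_0)<0$. Since the right-hand side of \eqref{quad} is zero,
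\[
\re F(is)=|n(z_0)|^2/|\Delta(z_0)|,\qquad|s|>s_0 .
\]
For $|s|\le s_0$, we use that $f$ is entire to write
\[
F(\delta+is)=f(is)M(\delta+is)f(is)^*+O\big(\delta|M(\delta+is)|\big).
\]
The first term has nonnegative real part. By (F4) and polarization, the error term is bounded and tends to $0$ for almost every $s$ as $\delta\to0$. Taking real parts in \eqref{intzero} and letting $\delta\to0$, we get
\[
\int_{|s|>s_0}\frac{|n(z_0)|^2}{|\Delta(z_0)|}\,ds\le0 .
\]
So $n$ vanishes at all large points of $i\R$, and the claim follows by analyticity.

\emph{Step 2: $n=0$ on the other two components.} Suppose $f\not\equiv0$, and let $\delta>0$ be small. On the ray $\arg\mu=-\pi+3\delta$, the cube roots have the arguments $-\frac\pi3+\delta$, $\frac\pi3+\delta$, and $\pi+\delta$. In \eqref{frep}, the first root has $\re\theta<0$, and the second does not contribute by Step 1. Hence $H(-\pi+3\delta)\le\sqrt3\,t\sin2\delta$. By (F2), $H(\pi)\le0$.

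On the ray $\arg z=\frac\pi3-\delta$, the definition of $n$ gives
\[
\limsup_{|z|\to\infty}|z|^{-2}\ln|n(z)|\le H(\pi-3\delta)-\sqrt3\,t\sin\big(\tfrac{2\pi}3-2\delta\big).
\]
By (F2) again, the right-hand side is negative for small $\delta$. Since $n$ is bounded for large $z$ in the sector $-\frac\pi6-\delta\le\arg z\le\frac\pi3-\delta$, (F3) shows that $n=0$ on the right component of $\Omega$. As $\theta$ is even, the same argument with $z$ replaced by $-z$ applies to the left component. Now \eqref{frep} gives $f=0$.
\end{proof}

\subsection{Transformation to a $\bar\partial$-problem}\label{dbarsec}
Fix an admissible $\tau>0$ and let $0<\tau'<\tau$. In this subsection, $m,Y,\alpha,\beta$ are evaluated at the base point $y$, and all constants are independent of $y$.

\begin{lemma}\label{hlemma}
For each $\sigma\in\{\pm\omega,\pm\omega^2\}$ there is a holomorphic function $h_\sigma=\sigma\zeta+O(1)$ on $\Sigma$ such that, for $|\im\zeta|>1$,
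\[
h_\sigma(\zeta)-m(\sigma\zeta)=\begin{cases}O(e^{-3\tau|\zeta|^2}),&\sigma=\pm\omega,\\O(|\zeta|^{-N})\text{ for every }N,&\sigma=\pm\omega^2.\end{cases}
\]
\end{lemma}

\begin{proof}
For $\sigma=\omega$, this is Definition \ref{Tdef}. For $\sigma=-\omega$, let
\[
g(\zeta,w)=\frac{\alpha(\zeta)+\beta(\zeta)w-Y_3(\zeta)}{w-m(\zeta)}.
\]
When $w-\omega\zeta$ is bounded, $g=-\omega^2\zeta+O(1)$ and $\partial_wg=O(1)$. For $|\im\zeta|>1$, \eqref{plane} gives
\[
g(\zeta,m(\omega\zeta))=\frac{Y_3(\omega\zeta)-Y_3(\zeta)}{m(\omega\zeta)-m(\zeta)}=\beta(\omega^2\zeta)=\overline{m(-\omega\bar\zeta)}.
\]
So we may define $h_{-\omega}$ by $\overline{h_{-\omega}(\bar\zeta)}=g(\zeta,h_\omega(\zeta))$. For $\sigma=\pm\omega^2$, we use the Borel--Ritt sum
\[
h_\sigma(\zeta)=\sigma\zeta+\sum_{j\ge1}m_j(y)(\sigma\zeta)^{-j}\big(1-e^{-\zeta/(1+\|m_j\|)}\big).
\]
Its $j$th term is at most $|\zeta|^{1-j}$ in modulus, so it has the same asymptotic expansion as $m(\sigma\zeta)$.
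\end{proof}

Let $\chi$ be a smooth cutoff, equal to $1$ on $[-\frac32,\frac32]$ and supported in $(-2,2)$. For $z=\sigma\zeta$ in one of the four half-strips $\sigma\Sigma$, the other cube roots of $z^3$ are $z'=\bar\sigma\zeta$ and $z''=\sigma^3\zeta\in\Omega$. Set
\begin{equation}\label{mtilde}
\tilde m(z)=\chi(\im\zeta)h_\sigma(\zeta)+(1-\chi(\im\zeta))m(z),\qquad\tilde Y(z)=\big(1,\ \tilde m(z),\ \alpha(z'')+\beta(z'')\tilde m(z)\big)^T.
\end{equation}
Outside the half-strips, let $\tilde m=m$ and $\tilde Y=Y$. By \eqref{plane}, these functions are smooth for large $|z|$. They satisfy $\tilde Y=(1,z+O(1),z^2+O(z))^T$.

Let $\mathbf e(z)=(1,z,z^2)^T$. Let $\chi_0$ be a smooth radial cutoff, equal to $0$ for $|z|\le R_2$ and to $1$ for $|z|\ge R_2+1$. There is a unique smooth matrix function $G(\mu)$ on $\C$ such that
\[
G(z^3)\mathbf e(z)=\mathbf e(z)+\chi_0(z)\big(\tilde Y(z)-\mathbf e(z)\big),\qquad z\in\C .
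\]
Conjugation by $\diag(1,z,z^2)$ turns $G$ into $I+O(\chi_0(z)/z)$. So for large $R_2$, $G$ is everywhere invertible and $G^{\pm1}$ grow at most polynomially. Define
\[
\Lambda=\begin{pmatrix}0&1&0\\0&0&1\\\mu&0&0\end{pmatrix},\qquad\Theta=(x-y)\Lambda-i\sqrt3\,t\Lambda^2,\qquad W=e^\Theta G^{-1}(\bar\partial G)e^{-\Theta}.
\]
Note that $\Theta(z^3)\mathbf e(z)=\theta(z)\mathbf e(z)$.

\begin{lemma}\label{Wlemma}
The function $W$ and each of its $(x,t)$-derivatives are $O((1+|\mu|)^{-N})$ for every $N$, uniformly for bounded $x-y$ and $t\in[0,\tau']$.
\end{lemma}

\begin{proof}
Only large $\mu=z^3$ needs attention. If $z$ is outside the half-strips, then $W\mathbf e(z)=0$. If $z=\sigma\zeta\in\sigma\Sigma$, then both $\bar\partial_\mu\tilde Y(z)$ and $\tilde Y(z)-\tilde Y(z')$ are multiples of $(0,1,\beta(z''))^T$. Therefore
\[
W\mathbf e(z)=\kappa\big(\mathbf e(z)-e^{\theta(z')-\theta(z)}\mathbf e(z')\big),\qquad\kappa=\frac{\bar\partial_\mu\tilde m(z)}{\tilde m(z)-\tilde m(z')}.
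\]
The factor $\kappa$ does not depend on $(x,t)$. It vanishes unless $\frac32\le|\im\zeta|\le2$, where it is $O(|h_\sigma(\zeta)-m(\sigma\zeta)|)$. Furthermore,
\[
\theta(z')-\theta(z)=(x-y)(\bar\sigma-\sigma)\zeta+\begin{cases}3t\zeta^2,&\sigma=\pm\omega,\\-3t\zeta^2,&\sigma=\pm\omega^2,\end{cases}
\]
and $\re((\bar\sigma-\sigma)\zeta)$ is bounded on $\Sigma$. Since $\tau'<\tau$, the claim follows from Lemma \ref{hlemma}.
\end{proof}

Let $\mathcal K\bn=\mathcal C(\bn W)$, acting on bounded continuous functions $\bn:\C\to\C^{1\times3}$. The images of the unit ball are uniformly H\"older continuous and $O(\mu^{-1})$, so $\mathcal K$ is compact. By Lemma \ref{Wlemma}, it depends smoothly on $(x,t)\in\R\times[0,\tau']$.

Suppose that $(I-\mathcal K)\bn$ is constant. Then $\bar\partial\bn=\bn W$, so
\begin{equation}\label{fdef}
f=\bn\,e^\Theta G^{-1}
\end{equation}
is entire. It satisfies condition $(a)$ of Problem \ref{prob}. For large $z$ outside the half-strips, the associated function $n$ is
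\begin{equation}\label{nn}
n(z)=\bn(z^3)\mathbf e(z).
\end{equation}

\begin{lemma}\label{invlemma}
The operator $I-\mathcal K$ is invertible for all $x,y\in\R$ and $t\in[0,\tau']$. For $x=y$, its inverse is bounded uniformly in $y$ and $t$.
\end{lemma}

\begin{proof}
If $\bn=\mathcal K\bn$, then $\bn=O(\mu^{-1})$. By \eqref{nn}, the function \eqref{fdef} solves the homogeneous problem, so $\bn=0$ by Lemma \ref{vanishing}. The Fredholm alternative gives invertibility.

Suppose that the norms of the inverses tend to infinity along a sequence $(y_j,t_j)$. Pass to a subsequence along which $t_j$ converges and the translates $(u_0,v_0)(\cdot+y_j)$ converge in $C^\infty_{\rm loc}$ to a pair in $\mathcal B$. Then $Y(y_j,z)$ converges to the function $Y(0,z)$ of the limit pair. By Montel's theorem, we may assume that the $h_\sigma$ converge locally uniformly, and their limits obey the bounds of Lemma \ref{hlemma} for the limit pair at the base point $0$.

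Thus the matrices $W_j$ converge pointwise to the matrix $W_\infty$ built from these limits. By Lemma \ref{Wlemma}, they converge in $L^1\cap L^3$, so $\mathcal K_j\to\mathcal K_\infty$ in norm. The first paragraph applies to the limit pair and shows that $I-\mathcal K_\infty$ is invertible. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{mainth}}
We may assume $T>0$. Every $\tau'<T$ is smaller than some admissible $\tau$, so it suffices to work on $[0,\tau']$. Let $\bn=(I-\mathcal K)^{-1}(1,0,0)$, which is smooth in $(x,t)$. By Lemma \ref{Wlemma},
\[
\bn\sim(1,0,0)+\sum_{j\ge1}\frac{\mu^{-j}}\pi\int_\C\nu^{j-1}\bn W\,dA(\nu),\qquad\mu\to\infty,
\]
and this expansion may be differentiated in $x$ and $t$. Hence \eqref{fdef} solves Problem \ref{prob}, with
\[
n\sim1+n_1z^{-1}+n_2z^{-2}+\cdots .
\]
The solution is unique by Lemma \ref{vanishing}. The $(x,t)$-derivatives of $f$ also satisfy condition $(a)$.

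\emph{The equation.} Take $y=0$ and define
\begin{equation}\label{abtilde}
\tilde a=-3\partial_xn_1,\qquad\tilde b=-3\partial_xn_2-3\partial_x^2n_1-\tilde an_1 .
\end{equation}
Let $\tilde L,\tilde A$ be the Lax operators with these coefficients. Then
\begin{align}
e^{-\theta}(\tilde L-z^3)(ne^\theta)&=3z^2n_x+3zn_{xx}+n_{xxx}+\tilde a(zn+n_x)+\tilde bn=O(z^{-1}),\nonumber\\
e^{-\theta}(\partial_t-\tilde A)(ne^\theta)&=n_t+i\sqrt3\big(2zn_x+n_{xx}+\tfrac23\tilde an\big)=O(z^{-1}).\label{tpart}
\end{align}
So $\tilde Lf-\mu f$ and $f_t-\tilde Af$ solve the homogeneous problem, and therefore vanish. It follows that $\tilde L_t-[\tilde A,\tilde L]$ annihilates $f$.

An operator $c_1\partial_x+c_0$ with $z$-independent coefficients which annihilates $f$ must be zero, as one sees by applying it to $ne^\theta$ and letting $z\to\infty$. Thus $\tilde L_t=[\tilde A,\tilde L]$. The functions $u,v$ defined from $\tilde a,\tilde b$ by \eqref{Ldef} therefore solve \eqref{system}; for the moment they may be complex. The first formula in \eqref{recover} is immediate. The vanishing of the $z^{-1}$-coefficient in \eqref{tpart} gives $\tilde b-\frac12\tilde a_x=-\frac{i\sqrt3}2\partial_tn_1$, which is the second formula.

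\emph{The initial data.} At $t=0$, the first row of $\Phi(x,\mu)$ solves Problem \ref{prob}, with $n=e^{-xz}\psi(x,z)$. By uniqueness it equals $f$. So $\tilde L|_{t=0}-L$ is an operator of order at most one which annihilates $f$, and $u,v$ have the initial values $u_0,v_0$.

\emph{Boundedness.} The solutions for the base points $y$ and $0$ differ by the factor $\Phi(y,\mu)$, which does not depend on $(x,t)$. Hence \eqref{abtilde} produces the same $\tilde a,\tilde b$ for every base point. By Lemmas \ref{Wlemma} and \ref{invlemma}, each $(x,t)$-derivative of $\bn$ at $x=y$ is bounded uniformly in $y$ and $t\in[0,\tau']$. The same then holds for $n_1$ and $n_2$, which are entries of $\frac1\pi\int\bn W\,dA$. So all derivatives of $u$ and $v$ are bounded on $\R\times[0,\tau']$.

\emph{Uniqueness and reality.} Let $(u,v)$ and $(\hat u,\hat v)$ be complex solutions with bounded derivatives and the same data. Then $w=u-\hat u$ satisfies $w_{tt}=w_{xxxx}+((1+u+\hat u)w)_{xx}$ with zero Cauchy data. By Lemma \ref{carleman}, $u=\hat u$, and then $v=\hat v$ by \eqref{system}. Taking $(\hat u,\hat v)=(\bar u,\bar v)$ shows that the solution is real. \qed

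\section{Schwartz class solutions}\label{schwartzsec}

For large real $\zeta$, we relate $\zeta$ to $k\in(0,i)$ by taking $\mu=\zeta^3$ in \eqref{kmu}. Then $3\zeta^2\sim\frac14|k|^{-2}$.

\begin{lemma}\label{jumplemma}
Let $u_0,v_0\in\mathcal S$. The function $m(x,\omega\zeta)$ extends from $\Sigma\cap\{\pm\im\zeta>1\}$ to a function $m^\pm(x,\zeta)$ which is holomorphic on $\Sigma\cap\{\pm\im\zeta>0\}$ and continuous up to the real axis. Uniformly in $x$, we have $m^\pm=\omega\zeta+O(1)$ and
\begin{equation}\label{jump}
|m^+-m^-|=\sqrt3\,\zeta\,|r_1(k)|\,(1+O(\zeta^{-1}))\qquad\text{for real }\zeta .
\end{equation}
\end{lemma}

\begin{proof}
Let $l_1,l_2,l_3$ be the roots of $l^3+l/4=\zeta^3$ that lie within $O(\zeta^{-1})$ of $\omega^2\zeta,\omega\zeta,\zeta$, respectively. For real $\zeta$ they are the $l_j(k)$. The difference $l_1-l_2$ is purely imaginary for real $\zeta$ and has derivative $-i\sqrt3+O(\zeta^{-2})$. So $\re(l_1-l_2)$ has the sign of $\im\zeta$.

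In the basis $\mathbf e(l_1),\mathbf e(l_2),\mathbf e(l_3)$, the Cauchy vector of a solution obeys a first-order system with matrix $\diag(l_1,l_2,l_3)+\mathsf U$, where $\int_\R|\mathsf U|dx=O(\zeta^{-1})$. For $\pm\im\zeta\ge0$, consider
\[
X^\pm_j(x)=\delta_{j2}+\int_{x_j}^xe^{(l_j-l_2)(x-x')}(\mathsf UX^\pm)_j(x')\,dx',\qquad x_1=\pm\infty,\quad x_2=x_3=+\infty .
\]
The exponentials have modulus at most $1$. So the Neumann series converges to a solution $X^\pm=(0,1,0)^T+O(\zeta^{-1})$, which is holomorphic in $\zeta$ and continuous up to the real axis. Then $\psi^\pm=e^{l_2x}\sum_jX_j^\pm$ solves $L\psi=\zeta^3\psi$, and
\[
m^\pm:=\frac{\psi^\pm_x}{\psi^\pm}=\frac{\sum_jl_jX^\pm_j}{\sum_jX^\pm_j}=\omega\zeta+O(1).
\]
By Lemma \ref{orthlemma}$(b)$, $m^\pm=m(x,\omega\zeta)$ for $\pm\im\zeta>1$.

Let $\zeta$ be real. Then $\psi^+=\psi_2$, and $\psi_1$ is given by the analogous series, with the same bounds. The behavior at $+\infty$ shows that $\psi^-=\psi_2+c\psi_1$ for some constant $c$. Since $X_1^-\to0$ as $x\to-\infty$, we have $s_{12}+cs_{11}=0$, so $c=-r_1$. Therefore
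\[
m^+-m^-=r_1\,\frac{\psi_2\,\partial_x\psi_1-\psi_1\,\partial_x\psi_2}{\psi^+\psi^-}=r_1(l_1-l_2)e^{(l_1-l_2)x}(1+O(\zeta^{-1})),
\]
which gives \eqref{jump}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schwartzth}]
We have $v_0\in\mathcal B$. The solution $u$ of Theorem \ref{mainth} satisfies $u_{tt}=u_{xxxx}+((1+u)u)_{xx}$ with Schwartz Cauchy data. By Lemma \ref{carleman}, it is a Schwartz class solution. Conversely, any Schwartz class solution $u$ gives a bounded solution of \eqref{system} with
\begin{equation}\label{vformula}
v=v_0+\int_0^t\big(u_x+(u^2)_x+u_{xxx}\big)dt' .
\end{equation}
So uniqueness and maximality follow from Theorems \ref{mainth} and \ref{blowth}.

Now let $\int_\R u_1=0$, so that $v_0\in\mathcal S$. Denote the right-hand side of \eqref{Tr} by $T_r$. By \eqref{jump}, $T_r\ge0$.

Let $0<\tau<T$. By \eqref{vformula}, $v(\cdot,t)$ is bounded in $\mathcal S$ for $t\in[0,\tau]$, so Lemma \ref{jumplemma} applies uniformly on this interval. The functions $m^\pm(x,t,\zeta)$ satisfy the integrated form of \eqref{tric} for $\pm\im\zeta>1$. By analyticity and continuity, they also satisfy it for real $\zeta$. Lemma \ref{timelemma}$(b)$ gives $|m^+-m^-|\le Ce^{-3\tau\zeta^2+C\zeta}$ at $t=0$. By \eqref{jump}, $T_r\ge\tau$. Hence $T_r\ge T$.

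Conversely, let $0<\tau<T_r$. By \eqref{jump}, the function $g(s)=e^{3\tau s^2}(m^+-m^-)(x,s)$ is continuous and decays like a Gaussian, uniformly in $x$. For $\zeta\in\Sigma$ with $\pm\im\zeta>0$, put
\[
h(x,\zeta)=m^\pm(x,\zeta)-\frac{e^{-3\tau\zeta^2}}{2\pi i}\int_{R_1}^\infty\frac{g(s)}{s-\zeta}\,ds .
\]
The integral is $O(|\im\zeta|^{-1/2})$ by the Cauchy--Schwarz inequality. In particular, $h$ is locally integrable. The jumps of the two terms cancel, so $\bar\partial h=0$ in the sense of distributions and $h$ is holomorphic on $\Sigma$. By the mean value property, $h-\omega\zeta$ is bounded after $R_1$ is increased by one. For $|\im\zeta|>1$, we have $h-m(x,\omega\zeta)=O(e^{-3\tau|\zeta|^2})$. So $\tau$ is admissible, and $T\ge T_r$.
\end{proof}

\section{Conserved densities}\label{densitysec}

We now prove Theorem \ref{densityth}. The argument is a version of the familiar link between Gevrey series and exponentially small jumps; see \cite{Ba}. Denote the right-hand side of \eqref{CH} by $T_*$. Replacing $v_0$ by $-v_0$ replaces $m(x,z)$ by $\overline{m(x,\bar z)}$ and $m_j$ by $\bar m_j$. In particular, it does not change $T_*$.

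\subsection{Proof that $T_*\ge\min(T,T_-)$}
Let $0<\tau<\min(T,T_-)$. Apply Lemma \ref{hlemma} to both $(u_0,v_0)$ and $(u_0,-v_0)$. By the above symmetry, all four functions $h_\sigma$ can be chosen with the error $O(e^{-3\tau|\zeta|^2})$. Define $\tilde m$ by \eqref{mtilde} and let $g=\chi_0(\tilde m-z)$.

The function $g$ is smooth and bounded on $\C$ and tends to $0$ along $\R$. Moreover, $|\bar\partial g|\le Ce^{-3\tau|z|^2}$ uniformly in the base point. By Liouville's theorem, $g=\mathcal C(\bar\partial g)$. Comparing expansions along $\R$, we obtain
\[
|m_j(y)|=\Big|\frac1\pi\int_\C z^{j-1}\bar\partial g\,dA\Big|\le C\int_0^\infty r^je^{-3\tau r^2}dr .
\]
Stirling's formula gives $\|m_j\|^{2/j}\le(1+o(1))\,j/(6e\tau)$. So $T_*\ge\tau$.

\subsection{Proof that $\min(T,T_-)\ge T_*$}
By symmetry, it is enough to show that $T\ge T_*$. Let $0<\tau'<\tau<T_*$. For large $z$, put $N_*=6\tau|z|^2$ and $N=\lfloor N_*\rfloor$. Then
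\[
\|m_j\|\,|z|^{-j}\le Ct_j,\qquad t_j:=\Big(\frac j{eN_*}\Big)^{j/2},\quad t_0:=1 .
\]
The numbers $t_j$ decrease for $0\le j\le N$, and they satisfy $t_pt_q\le t_{p+q}$ and $t_{N-1}\le Ce^{-3\tau|z|^2}$.

Let $\tilde w=\sum_{j\le N}m_jz^{-j}$. Then $\|\tilde w\|\le C(t_1+t_2+Nt_3)=O(z^{-1})$. Expand $E(\tilde w)$, defined in \eqref{Edef}, in powers of $z$. By \eqref{recursion}, the coefficient of $z^{-p}$ vanishes for $p\le N-2$. There remain $O(N^3)$ terms. Up to a constant or a factor $a$, each has the form $z^c\partial_x^d\Pi$ with $c,d\le2$, where $\Pi$ is a product of at most three factors $m_jz^{-j}$ whose indices are at most $N$ and sum to at least $N-1$.

Lowering the indices until their sum is $N-1$ shows that $\|\Pi\|\le Ct_{N-1}$. By \eqref{Dinv} and \eqref{stability},
\begin{equation}\label{optimal}
\|m-z-\tilde w\|\le C|z|^Ce^{-3\tau|z|^2}\qquad\text{for large }z\in\Omega .
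\end{equation}

It remains to make this approximation holomorphic. Let $\eta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $z=\omega\zeta$, set
\[
g(\zeta)=z+\sum_{j\ge1}\eta(6\tau|z|^2-j)\,m_j(x)z^{-j}.
\]
Only the term with $j=N$ can be partially cut off. So $g-z-\tilde w$ and $\bar\partial g$ are $O(|\zeta|e^{-3\tau|\zeta|^2})$. Therefore
\[
h=g-e^{-3\tau'\zeta^2}\,\mathcal C\big(\mathbf 1_\Sigma\,e^{3\tau'\zeta^2}\bar\partial g\big)
\]
is holomorphic on $\Sigma$, and $h-g=O(e^{-3\tau'|\zeta|^2})$ uniformly in $x$. By \eqref{optimal}, $\tau'$ is admissible. \qed

\appendix
\section{Uniqueness and propagation of decay}

The following lemma rests on a Carleman estimate of the type introduced for abstract evolution equations in \cite{AN}.

\begin{lemma}\label{carleman}
Let $c$ and $w$ be complex-valued, smooth, and bounded with all derivatives on $\R\times[0,\tau]$. Suppose that $w_{tt}=w_{xxxx}+(cw)_{xx}$, and let $0<\tau'<\tau$.
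\begin{enumerate}[$(a)$]
\item If $w(\cdot,0)=w_t(\cdot,0)=0$, then $w=0$ on $\R\times[0,\tau']$.
\item If $w(\cdot,0),w_t(\cdot,0)\in\mathcal S$, then $w(\cdot,t)$ is bounded in $\mathcal S$ for $t\in[0,\tau']$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $\|\cdot\|$ is the norm of $L^2(\R)$, and all constants are independent of $y\in\R$. Let $\tilde w=w/\cosh(x-y)$ and $B=1-\partial_x^2$. Then $\tilde w_{tt}=B^2\tilde w+P\tilde w$, where $P$ is a differential operator in $x$ of order at most three with bounded coefficients. Set
\[
U=(\tilde w_t+B\tilde w,\ \tilde w_t-B\tilde w),\qquad\mathcal A=\diag(B,-B).
\]
Then $\|U\|\le C$ and $U_t-\mathcal AU=(P\tilde w,P\tilde w)$. Since $\|P\tilde w\|\le C\|B^{3/2}\tilde w\|$, we have
\[
\|U_t-\mathcal AU\|\le C_0\||\mathcal A|^{1/2}U\|.
\]

Fix $\tau''\in(\tau',\tau)$ and a smooth $\eta(t)$ equal to $1$ on $[0,\tau'']$ and to $0$ near $\tau$. Let $\gamma=2C_0^2+1$, $\phi(t)=e^{-\gamma t}$, and $V=e^{s\phi}\eta U$ with $s\ge1$. Expanding the square and integrating by parts in $t$ gives
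\begin{multline*}
\int_0^\tau\|V_t-(\mathcal A+s\phi')V\|^2dt\\
=\int_0^\tau\Big(\|V_t\|^2+\|(\mathcal A+s\phi')V\|^2+s\gamma^2\phi\|V\|^2\Big)dt+\big\langle(\mathcal A-s\gamma)V(0),V(0)\big\rangle .
\end{multline*}
Since $V_t-(\mathcal A+s\phi')V=e^{s\phi}(\partial_t-\mathcal A)(\eta U)$, the left-hand side is at most
\[
2C_0^2\int_0^\tau\||\mathcal A|^{1/2}V\|^2dt+Ce^{2s\phi(\tau'')}.
\]
For real $\lambda$, we have $2C_0^2|\lambda|\le(\lambda+s\phi')^2+C_0^4+2C_0^2s\gamma\phi$. Apply this to $\mathcal A$ by the spectral theorem. With $\delta=\|U(0)\|_{H^1}$, we obtain
\[
\int_0^\tau(s\gamma\phi-C_0^4)\|V\|^2dt\le Cse^{2s}\delta^2+Ce^{2s\phi(\tau'')}.
\]
Hence, for all large $s$,
\[
\int_0^{\tau'}\|U\|^2dt\le Cse^{2s}\delta^2+Ce^{-2s(\phi(\tau')-\phi(\tau''))}.
\]

In case $(a)$, $\delta=0$ and we let $s\to\infty$. In case $(b)$, $\delta$ decays faster than any power of $|y|$. Taking $s=N\ln|y|$ with $N$ arbitrary, we see that the $L^2$-norm of $w$ on $[y-1,y+1]\times[0,\tau']$ also decays faster than any power of $|y|$. All derivatives of $w$ are bounded, so the Gagliardo--Nirenberg inequalities on this rectangle give the same decay for the supremum of each derivative.
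\end{proof}

\end{document}
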